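\documentclass[a4paper,11pt,twoside]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ko}{\mathcal{O}}
\newcommand{\ke}{\mathcal{E}}
\newcommand{\ki}{\mathcal{I}}
\newcommand{\kk}{\mathcal{K}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ext}{\mathrm{Ext}}

\begin{document}

\title[Positive entropy and Picard numbers of threefolds]{Positive entropy and Picard numbers of rationally connected threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

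\begin{abstract}
We prove that a smooth rationally connected threefold has Picard number at least twelve if it carries an automorphism of positive entropy preserving a birational fibration in rational or elliptic curves. The same bound holds, with no assumption on the automorphism besides positive entropy, for iterated smooth blow-ups of Fano threefolds, provided that no center is a curve of genus at least two with normal bundle of degree zero. The bound is attained by blow-ups of $\PP^3$ and of the quadric along eleven lines.
\end{abstract}

\maketitle

\section{Introduction}

A basic question in complex dynamics is how complicated a smooth projective variety $X$ has to be in order to carry an automorphism $f$ of positive entropy. By the theorems of Gromov and Yomdin, positive entropy means that $f^*$ has an eigenvalue larger than one on the N\'eron--Severi space (see \cite{oguiso}). The Picard number $\rho(X)$ is therefore the first invariant to look at.

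For rational surfaces the answer is classical. The work of Nagata \cite{nagata} implies that a rational surface $S$ with such an automorphism satisfies
$$\rho(S)\geq 11,$$
so that one has to blow up at least ten points of the plane. Ten suitably chosen points are enough, as shown by Coble surfaces \cite{cantat-dolgachev} and by the examples of Bedford--Kim \cite{bedford-kim} and McMullen \cite{mcmullen}. Behind this bound there are two facts: $K_S^2$ is negative by the Hodge index theorem, and $K_S^2=10-\rho(S)$ by Noether's formula.

In dimension three there is no formula expressing an intersection number of the canonical class in terms of the Picard number. The product of $\PP^1$ with one of the surfaces above has Picard number $12$, and the problem is whether a rational threefold can do better. The most studied candidates are the iterated blow-ups of $\PP^3$ along smooth centers, for which Bedford asked whether positive entropy occurs at all (see \cite[Question 1]{lesieutre}). It does not if all the centers are points, by Truong \cite{truong1} and Bayraktar--Cantat \cite{bayraktar-cantat}. Truong \cite{truong1,truong2} also excluded many sequences of blow-ups of Fano threefolds along curves, under numerical conditions on the centers and their normal bundles. The strongest general result we know of is due to Lesieutre \cite{lesieutre}: an automorphism of positive entropy of an iterated smooth blow-up of a Fano threefold preserves a nontrivial rational fibration. This fails for arbitrary rational threefolds \cite{oguiso-truong}. These results restrict the nature of the centers or of the automorphism, but they do not give a threshold for the number of blow-ups.

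We determine this threshold, up to one special type of center. We say that $f$ has an \emph{invariant fibration of genus $g$} if an iterate of $f$ permutes the fibers of a dominant rational map from $X$ to a surface, whose general fiber is an irreducible curve of geometric genus $g$. The map need not be a morphism.

\begin{theorem}\label{main1}
Let $X$ be a smooth projective rationally connected threefold, and $f$ an automorphism of $X$ of positive entropy with an invariant fibration of genus $g\leq 1$. Then $\rho(X)\geq 12$. If $g=1$, then $\rho(X)\geq 13$.
\end{theorem}

Rational connectedness cannot be weakened to uniruledness, as we show in \ref{non-rational}. Notice that the theorem is not a formal consequence of Nagata's. The threefold $X$ need not map to any smooth model of the base, and the Picard number of a singular model can be smaller than eleven.

For blow-ups, the fibration can be produced from the exceptional divisors, and its genus is controlled by the centers.

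\begin{theorem}\label{main2}
Let $X=X_m\to\cdots\to X_0$ be a sequence of blow-ups along points and smooth connected curves. Suppose that $X_0$ is a smooth projective rationally connected threefold without automorphisms of positive entropy, for instance a Fano threefold, and that
\begin{equation}\label{hyp}
\text{every center of genus at least $2$ has normal bundle of nonzero degree.}
\end{equation}
If $X$ has an automorphism of positive entropy, then $\rho(X)\geq 12$.
\end{theorem}

Condition (\ref{hyp}) puts no restriction on points, rational curves or elliptic curves. If $\rho(X_0)=1$, the theorem says that at least eleven blow-ups are needed. This number cannot be improved.

\begin{theorem}\label{main3}
Let $X_0$ be $\PP^3$ or the smooth quadric threefold. There are eleven lines in $X_0$ such that the threefold obtained by blowing up their strict transforms, one after the other, has an automorphism of positive entropy.
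\end{theorem}

In particular, the threefolds asked for by Bedford exist, and eleven is the exact minimal length of a sequence satisfying (\ref{hyp}) which produces one. We have not been able to remove (\ref{hyp}), and we do not prove the bound $\rho(X)\geq 12$ for all rationally connected threefolds. Remark \ref{what-is-left} lists the missing cases.

The proof of Theorem \ref{main1} uses a minimal model program which is trivial on the two leading eigenclasses of $f$. We do not ask that $f$ stay regular along the way. What we keep is the fact that the Riemann--Roch polynomial is constant on the lines spanned by the eigenclasses, a property which passes to the base of the fibration. For $g=0$, it gives Nagata's bound on a resolution of the base, and we show that $X$ has one extra divisor for each exceptional curve of this resolution. For $g=1$, it gives $K\cdot c_2\geq 0$ on the last model. That model must then have many singularities, and a theorem of Cascini and Zhang \cite{cascini-zhang} concludes. To deduce Theorem \ref{main2} we rely on the analysis of non-periodic exceptional divisors introduced in \cite{lesieutre}.

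Section \ref{sec-prel} collects the facts we need on eigenclasses, Euler characteristics and terminal threefolds. Section \ref{sec-fib} describes invariant fibrations, minimal models and exceptional divisors. The two lower bounds are proved in Section \ref{sec-bound}. Theorem \ref{main3} is proved in Section \ref{sec-space} for $\PP^3$ and in Section \ref{sec-quadric} for the quadric.

\subsection*{Notations}
All varieties are projective over $\CC$. We write $N^1(V)$ and $N_1(V)$ for the real vector spaces of divisors and of curves on $V$ modulo numerical equivalence, and $\rho(V)$ for their dimension. On a threefold, the product of two divisor classes is regarded as an element of $N_1$. Projective bundles parametrize lines.

\section{Preliminaries}\label{sec-prel}

The material of this Section is known. In \ref{terminal} we state the results of three-dimensional birational geometry that are used later without proof.

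\subsection{Entropy and eigenclasses}\label{eigen}
Let $X$ be a smooth threefold. For $A\in N^1(X)$, consider the bilinear form $q_A(x,y)=A\cdot x\cdot y$ on $N^1(X)$. By the Hodge index theorem, $q_A$ has signature $(1,\rho(X)-1)$ if $A$ is ample. By continuity, it has at most one positive eigenvalue if $A$ is nef. In the latter case, every totally isotropic plane meets the kernel of $q_A$ nontrivially.

Let $f$ be an automorphism of $X$ of positive entropy. Denote by $\lambda$ and $\mu$ the spectral radii of $f^*$ and $(f^{-1})^*$ on $N^1(X)$. Both are larger than one. The Perron--Frobenius theorem for the nef cone provides nonzero nef classes $\theta_+$ and $\theta_-$ with
$$f^*\theta_+=\lambda\,\theta_+,\qquad f^*\theta_-=\mu^{-1}\theta_-.$$
We fix them once and for all, and put $\theta=\theta_++\theta_-$.

\begin{lemma}\label{lem-eigen}
{\rm (i)} The number $\lambda^n$ is irrational for all $n\neq 0$.

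{\rm (ii)} If $\beta\in N_1(X)$ is fixed by an iterate of $f$, then $\theta_\pm\cdot\beta=0$.

{\rm (iii)} We have $\theta^2\cdot P>0$ for every big divisor $P$.

{\rm (iv)} If $\lambda\geq\mu$, then $\theta_+^2=0$.
\end{lemma}
\begin{proof}
The number $\lambda$ is an algebraic unit larger than one, which gives (i), and (ii) is immediate. The nef classes $\theta_\pm$ are not proportional, so $q_H(\theta_+,\theta_-)>0$ for $H$ ample. Writing a multiple of $P$ as ample plus effective gives (iii). The last point was observed by Truong \cite{truong1}: the spectral radius of $f^*$ on $N_1(X)$ is $\mu$, while $f^*\theta_+^2=\lambda^2\theta_+^2$.
\end{proof}

By (ii) and (iii), or directly from the finiteness of the stabilizer of an ample class in the automorphism group of the lattice preserving the intersection form, one sees that a Fano threefold has no automorphism of positive entropy. Indeed $f^*$ preserves $-K_X$ and the form $q_{-K_X}$, which is negative definite on the orthogonal of $-K_X$.

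\subsection{Euler characteristics}
For a smooth variety $V$, let $\chi_V:N^1(V)\to\RR$ be the polynomial which computes the Euler characteristic of line bundles. For a surface $S$ and a threefold $W$ we have
\begin{align}
\chi_S(y)&=\chi(\ko_S)+\tfrac12\,y\cdot(y-K_S),\label{rr2}\\
\chi_W(x)&=\chi(\ko_W)+\tfrac1{12}\,x\cdot(K_W^2+c_2(W))-\tfrac14\,x^2\cdot K_W+\tfrac16\,x^3.\label{rr3}
\end{align}

\begin{lemma}\label{lem-chi}
{\rm (i)} Let $q:W\to V$ be a surjective morphism of smooth varieties which is birational, or has general fiber $\PP^1$. Then $\chi_W(q^*x)=\chi_V(x)$ for all $x\in N^1(V)$.

{\rm (ii)} With the notation of \ref{eigen}, $\chi_X(t\theta_\pm)$ does not depend on $t\in\RR$.
\end{lemma}
\begin{proof}
In (i) we have $Rq_*\ko_W=\ko_V$ by \cite[Thm. 7.1]{kollar}. The projection formula gives the equality for line bundles, and hence for real classes. In (ii), the polynomial $\chi_X$ is invariant under $f^*$. So $\chi_X(t\theta_+)$ is invariant under $t\mapsto\lambda t$, and has to be constant. The same argument applies to $\theta_-$.
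\end{proof}

\subsection{Terminal threefolds}\label{terminal}
We use the minimal model program for $\QQ$-factorial terminal threefolds as in \cite{kollar-mori}. Every sequence of divisorial contractions and flips of $K$-negative extremal rays is finite, and discrepancies do not decrease along it.

A terminal threefold $Y$ has isolated rational singularities. The \emph{index} of a point $y$ is the least $r\geq 1$ such that $rK_Y$ is Cartier at $y$. The index one cover is smooth or an isolated hypersurface singularity, and so has simply connected link. Hence the local fundamental group at $y$ is cyclic of order $r$.

\begin{proposition}[\cite{shokurov}]\label{prop-discr}
If $y\in Y$ has index $r$, then for each $j=1,\ldots,r-1$ there is an exceptional divisor centered at $y$ with discrepancy $j/r$.
\end{proposition}

To $Y$ is attached its basket of cyclic quotient singularities \cite{reid}. Let $r_1,\ldots,r_s$ be their indices, and put $\Xi(Y)=\sum r_i$. Choose a resolution $\nu:Y'\to Y$ which is an isomorphism over the smooth locus, and put $K_Y\cdot c_2=\nu^*K_Y\cdot c_2(Y')$. Reid's formula \cite[Cor. 10.3]{reid} reads
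\begin{equation}\label{reid}
24\,\chi(\ko_Y)=-K_Y\cdot c_2+\sum_{i=1}^s\Bigl(r_i-\frac1{r_i}\Bigr).
\end{equation}

\begin{proposition}[{\cite[Prop. 3.3]{cascini-zhang}}]\label{prop-basket}
If $Y$ is obtained from a smooth threefold $X$ by a sequence of steps of the $K_X$-minimal model program, then $\Xi(Y)\leq 2\rho(X)$.
\end{proposition}

Finally, let $Y\to T$ be the contraction of a $K$-negative extremal ray of a $\QQ$-factorial terminal threefold onto a surface. All its fibers have dimension one, and the general one is $\PP^1$. We call it a \emph{Mori conic bundle}.

\begin{proposition}[{\cite[Thm. 1.2.7]{mori-prokhorov}}]\label{prop-base}
The base of a Mori conic bundle has only Du Val singularities of type $A$.
\end{proposition}

\section{Minimal models, invariant fibrations and exceptional divisors}\label{sec-fib}

In this Section and in the next one, $X$ is a smooth rationally connected threefold and $f$ is an automorphism of $X$ of positive entropy.

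\subsection{A $\theta$-trivial minimal model program}

\begin{lemma}\label{lem-mmp}
There is a sequence of steps $X\dashrightarrow Y$ of the $K_X$-minimal model program with the following properties. There are nef classes on $Y$, still denoted by $\theta_\pm$, whose pull-backs to a common resolution of $X$ and $Y$ agree with those of $\theta_\pm$. Moreover, one of the following holds:
\begin{itemize}
\item[(A)] there is a Mori conic bundle $Y\to T$, and $\theta_\pm$ are pulled back from $T$;
\item[(B)] $K_Y\cdot C\geq 0$ for every curve $C\subset Y$ with $\theta\cdot C=0$.
\end{itemize}
\end{lemma}
\begin{proof}
At each step, consider the face of the closed cone of curves on which $\theta$ vanishes. Its extremal rays generate it and are extremal in the whole cone. If none of them is $K$-negative, we are in case (B). Otherwise we contract a $K$-negative one. Being nef, both $\theta_+$ and $\theta_-$ vanish on it, so they are pulled back from nef classes on the target.

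If the contraction is birational, we continue with the target, or with the flip and the pull-backs of these classes. If it is of fiber type, its target carries two linearly independent divisor classes. It is then a surface, and we are in case (A).
\end{proof}

\subsection{Invariant fibrations}

\begin{definition}
An \emph{invariant fibration of genus $g$} is a dominant rational map $p:X\dashrightarrow S$ to a surface, with irreducible general fiber of geometric genus $g$, such that $p\circ f^k=h\circ p$ for some $k\geq1$ and some birational self-map $h$ of $S$.
\end{definition}

Let $p$ be such a fibration, and let $Y$ be either $X$ or the threefold of Lemma \ref{lem-mmp}. We flatten the closure of the graph in $X\times Y\times S$ over a smooth birational model of $S$, which we still call $S$. Let $W_0$ be the normalization of the result, and $W$ a resolution of $W_0$. We obtain a diagram
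\begin{equation}\label{diagram}
\vcenter{\xymatrix{
X & W \ar[l]_{\pi} \ar[r]^{\psi} \ar[d]^{q} & Y \\
& S &
}}
\end{equation}
where $\pi$ and $\psi$ are birational, all three maps factor through $W_0$, and $q_0:W_0\to S$ is equidimensional with connected fibers. Let $F$ be a general fiber of $q$. It is a smooth curve of genus $g$.

\begin{lemma}\label{lem-fib}
There are nef classes $\eta_\pm$ on $S$ such that $\psi^*\theta_\pm=q^*\eta_\pm$. Their sum $\eta$ satisfies $\eta^2>0$. No $\psi$-exceptional divisor dominates $S$, and on $Y$ we have
$$\theta^3=0,\qquad \theta^2=(\eta^2)\,\psi_*F,\qquad K_Y\cdot\psi_*F=2g-2.$$
\end{lemma}
\begin{proof}
The class $\pi_*F$ is fixed by $f^k$, so $\pi^*\theta_\pm\cdot F=0$ by Lemma \ref{lem-eigen}. We use the following result of Lehmann \cite[Thm. 1.2]{lehmann}: for an equidimensional fibration of a normal variety over a $\QQ$-factorial base, a nef real class which is trivial on the general fiber is a pull-back. Applied to $q_0$, it gives the classes $\eta_\pm$. They are nef and not proportional, hence $\eta^2>0$.

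We now have $(\psi^*\theta)^2=(\eta^2)F$ and $(\psi^*\theta)^3=0$, which give the first two formulas. If $G$ is a $\psi$-exceptional divisor, then $(\eta^2)\,G\cdot F=G\cdot(\psi^*\theta)^2=0$, so $G$ does not dominate $S$. It follows that $\psi^*K_Y\cdot F=K_W\cdot F=2g-2$.
\end{proof}

\subsection{Non-periodic exceptional divisors}
Lesieutre \cite{lesieutre} proved that a non-periodic exceptional divisor gives rise to an invariant fibration over a surface. We need to control the genus of the fibers, so we give a complete proof of the version below. Its numerical part, notably the use of the irrationality of $\lambda$, follows his argument. The fibration is obtained here from rational functions, where he uses the Hilbert scheme.

\begin{proposition}\label{prop-exc}
Let $\sigma:X\to X'$ be the blow-up of a smooth threefold along a point or a smooth connected curve $\Gamma$. One of the following holds.

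{\rm (i)} An iterate of $f$ descends to an automorphism of $X'$ of positive entropy.

{\rm (ii)} The center $\Gamma$ is a curve whose normal bundle has degree zero, and $f$ has an invariant fibration whose genus $g$ is such that $2g-2$ is a positive multiple of $2g(\Gamma)-2$.
\end{proposition}
\begin{proof}
Let $E$ be the exceptional divisor, and put $E_n=f^n(E)$. Let $R\subset E$ be a line or a fiber of $E\to\Gamma$, so that $E\cdot R=-1$.

Suppose first that $E_k=E$ for some $k>0$. A geometrically ruled surface has at most two rulings, so $f^{2k}$ permutes the fibers of $\sigma$ and descends to $X'$. The decomposition $N^1(X)=\sigma^*N^1(X')\oplus\RR E$ shows that the entropy stays positive. This is case (i).

From now on the $E_n$ are pairwise distinct. Replacing $f$ by its inverse if necessary, we can assume $\theta_+^2=0$. Fix an ample class $H$.

\smallskip
\emph{Step 1: $\theta_+\cdot E\neq0$.} Otherwise all the $E_n$ lie in the $q_H$-orthogonal of $\theta_+$. On this subspace $q_H$ is negative semidefinite, with kernel $\RR\theta_+$. No $E_n$ lies in the kernel, since $E_n$ is effective and not nef. Moreover $q_H(E_n,E_m)\geq0$ for $n\neq m$. We would get infinitely many nonzero vectors in a Euclidean space making pairwise right or obtuse angles, which is impossible.

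\smallskip
\emph{Step 2: the normal bundle.} The class $\theta_+|_E$ is nonzero, nef and of square zero. So $E$ is not a plane, and $\Gamma$ is a curve. On the ruled surface $E$ there is a unique class $\xi$ with $\xi^2=0$ and $\xi\cdot R=1$. It is rational, and $K_E\cdot\xi=2g(\Gamma)-2$. We have $\theta_+|_E=c\,\zeta$, where $c>0$ and $\zeta$ is either $R$ or $\xi$.

Let us regard these classes in $N_1(X)$. Then $\theta_+\cdot E_n=c\lambda^nf^n_*\zeta$, and computing $\theta_+\cdot E\cdot E_n$ in two ways gives
$$E_n\cdot\zeta=\lambda^n\,(E\cdot f^n_*\zeta).$$
Both intersection numbers are rational, so $E_n\cdot\zeta=0$ for all $n\neq0$. The sequence $E_n\cdot\zeta$ satisfies the linear recurrence given by the characteristic polynomial of $f_*$, whose constant term is nonzero. Therefore $E\cdot\zeta=0$ as well, and this forces $\zeta=\xi$.

Being orthogonal to $\xi$, each restriction $E_n|_E$ is equal to $a_n\xi$, where $a_n=E_n\cdot R$. In particular $\deg N_{\Gamma/X'}=-E^3=0$. By adjunction,
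\begin{equation}\label{Kxi}
K_X\cdot\xi=2g(\Gamma)-2.
\end{equation}

\smallskip
\emph{Step 3: the class $\theta\cdot E$.} The $a_n$ satisfy the same recurrence and $a_0=-1$, so $a_n\neq0$ for some $n>0$. In $N_1(X)$ we have
$$a_n\,\xi=E\cdot E_n=f^n_*(E\cdot E_{-n})=a_{-n}\,f^n_*\xi.$$
Thus $\xi$, which is nonzero by Step 1, is a rational eigenvector of $f^n_*$. Its eigenvalue is $\pm1$, and so $\theta_-\cdot\xi=0$. This means that $\theta_-|_E$ is a multiple of $\xi$ too. Consequently $\theta\cdot E$ is a positive multiple of $\xi$, and $\theta\cdot E^2=0$. Furthermore, each of the eigenvectors $\theta_+^2$, $\theta_+\theta_-$ and $\theta_-^2$ is orthogonal to $E$. Hence $\theta^2\cdot E_n=0$ for all $n$.

\smallskip
\emph{Step 4: the fibration.} Consider the rational functions on $X$ whose divisor is a combination of the $E_n$. Let $\kk$ be the algebraic closure in $\CC(X)$ of the field they generate. It is stable under $f$. Since $X$ is rationally connected, $\Pic(X)$ is finitely generated. So all but finitely many $E_n$ occur in the divisor of such a function, and $\kk\neq\CC$.

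If $\kk$ had transcendence degree three, some effective combination of the $E_n$ would be big. This contradicts Step 3 and Lemma \ref{lem-eigen} (iii). If $\kk$ had transcendence degree one, it would define a rational map to a curve with integral general fiber, and infinitely many $E_n$ would be components of fibers. Some $E_n$ would then be numerically equivalent to a different prime divisor. This is impossible, because $E_n$ is covered by curves on which it has degree $-1$.

So $\kk$ is the function field of a surface, and it defines an invariant fibration. Let $g$ be its genus.

\smallskip
\emph{Step 5: the genus.} We apply Lemma \ref{lem-fib} with $Y=X$. Together with Step 3, it gives $\theta^3=\theta^2\cdot E=\theta\cdot E^2=0$. The plane spanned by $\theta$ and $E$ is then totally isotropic for $q_\theta$, and it meets the kernel. In other words, $\theta^2$ and $\theta\cdot E$ are proportional. Both have positive degree with respect to $H$, so $\pi_*F$ is a positive multiple of $\xi$. We conclude by comparing $K_X\cdot\pi_*F=2g-2$ with (\ref{Kxi}).
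\end{proof}

\section{Bounding the Picard number}\label{sec-bound}

We now prove Theorems \ref{main1} and \ref{main2}. Let $Y$ be the threefold given by Lemma \ref{lem-mmp}. Its two possible outcomes call for different arguments, and we take them in turn.

\subsection{Rational fibers}
The first lemma is a standard consequence of the base change construction used in \cite{mori-prokhorov}.

\begin{lemma}\label{lem-index}
Let $Y\to T$ be a Mori conic bundle, and $t\in T$ a singular point of type $A_{r-1}$. The fiber over $t$ contains a point whose index is a multiple of $r$.
\end{lemma}
\begin{proof}
Analytically near $t$, the surface $T$ is the quotient of a ball $B\subset\CC^2$ by a cyclic group $G$ of order $r$, acting freely away from the origin. Let $Z$ be the normalization of $Y\times_TB$. The fiber over $t$ is a curve, so $Z\to Y$ is \'etale in codimension one. It follows that $Z$ is terminal and that $-K_Z$ is ample over $B$.

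By relative Kawamata--Viehweg vanishing, the reduced central fiber $C$ of $Z\to B$ is a connected curve with $H^1(C,\ko_C)=0$. Hence $H^1(C,\QQ)=0$. The Lefschetz number of a generator of $G$ on $C$ is then one plus the number of invariant components. So $G$ has a fixed point $z\in C$.

Let $y$ be the image of $z$ in $Y$. By purity of the branch locus, $(Z,z)\to(Y,y)$ restricts to a connected \'etale cover of degree $r$ of a punctured neighbourhood of $y$. Thus $r$ divides the order of the local fundamental group, which is the index of $y$.
\end{proof}

\begin{proposition}\label{prop-A}
In case {\rm (A)}, we have $\rho(X)\geq12$.
\end{proposition}
\begin{proof}
Let $S\to T$ be the minimal resolution. The surface $S$ is rational, because $X$ is rationally connected. Choose a smooth threefold $W$ with birational morphisms to $X$ and $Y$, such that the induced map $q:W\to S$ is a morphism. Its general fiber is $\PP^1$. On $W$, the classes $\theta_\pm$ are the pull-backs of two non-proportional nef classes $\eta_\pm$ on $S$.

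By Lemma \ref{lem-chi}, the polynomial
$$\chi_S(t\eta_\pm)=\chi_W(t\,q^*\eta_\pm)=\chi_X(t\theta_\pm)$$
is constant. Formula (\ref{rr2}) gives $K_S\cdot\eta_\pm=0$. Since $(\eta_++\eta_-)^2>0$ and $K_S$ is not numerically trivial, the Hodge index theorem yields $K_S^2<0$. By Noether's formula,
\begin{equation}\label{nagata}
\rho(S)=10-K_S^2\geq11.
\end{equation}

It remains to compare $\rho(S)$ with $\rho(X)$. By Proposition \ref{prop-base}, the singular points of $T$ have types $A_{r_1-1},\ldots,A_{r_l-1}$. Setting $e=\sum(r_i-1)$, we have $\rho(S)=\rho(T)+e$.

By Lemma \ref{lem-index} and Proposition \ref{prop-discr}, there are at least $e$ distinct exceptional divisors over $Y$ with discrepancy less than $1$. Their discrepancies over $X$ are not larger. As $X$ is smooth, every exceptional divisor over $X$ has discrepancy at least $1$. So these $e$ divisors lie on $X$, and are contracted by $X\dashrightarrow Y$. Each contracted divisor lowers the Picard number by one, and flips preserve it. We obtain
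$$\rho(X)\geq\rho(Y)+e=\rho(T)+1+e=\rho(S)+1,$$
and (\ref{nagata}) finishes the proof.
\end{proof}

\subsection{Elliptic fibers}

\begin{proposition}\label{prop-B}
In case {\rm (B)}, if $f$ has an invariant fibration of genus one, then $\rho(X)\geq13$.
\end{proposition}
\begin{proof}
We use diagram (\ref{diagram}) and the classes $\eta_\pm$ of Lemma \ref{lem-fib}. The plan is to express $K_Y\cdot c_2$ as an intersection number of two classes $N$ and $M$ on $S$.

\smallskip
\emph{The class $N$.} Let $D$ be the pull-back of $K_Y$ to $W_0$. No $\psi$-exceptional divisor dominates $S$, so $D$ restricts to the canonical class of the generic fiber, which is trivial. Hence $D$ is $\QQ$-linearly equivalent to a divisor with no horizontal component. Curves in the fibers of $q_0$ have degree zero with respect to $\theta$, so $D$ is nef over $S$ by (B).

By Zariski's lemma, over the generic point of each curve of $S$ our vertical divisor is a multiple of the full fiber. Since $q_0$ is equidimensional, we get a $\QQ$-divisor $N$ on $S$ with
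$$\psi^*K_Y=q^*N.$$
Let $\Delta\subset S$ be a curve with $\eta\cdot\Delta=0$, and choose a curve in $W$ mapping onto $\Delta$. Its image in $Y$ is a point or a curve orthogonal to $\theta$. By (B) again,
\begin{equation}\label{Nnef}
\eta\cdot\Delta=0\quad\Longrightarrow\quad N\cdot\Delta\geq0.
\end{equation}

\smallskip
\emph{The class $M$.} For $y\in N^1(S)$ we have $(q^*y)^3=0$ and $(q^*y)^2\cdot K_W=0$, because $K_W\cdot F=0$. By (\ref{rr3}), there is a unique rational class $M\in N^1(S)$ such that
\begin{equation}\label{defM}
\chi_W(q^*y)=\chi(\ko_W)+M\cdot y\qquad\text{for all } y.
\end{equation}
Let $B\subset S$ be a general member of a very ample linear system, and $\Sigma=q^{-1}(B)$. Taking $y=-B$ in (\ref{defM}) gives $M\cdot B=\chi(\ko_\Sigma)$. This number is nonnegative, since $\Sigma$ is a smooth surface with a fibration of genus one. Therefore $M$ is pseudo-effective.

On the other hand, $M\cdot\eta_\pm=0$ by Lemma \ref{lem-chi}. Consider the Zariski decomposition $M=P+\sum m_j\Delta_j$, with $P$ nef and $m_j>0$. We get $\eta\cdot P=0$ and $\eta\cdot\Delta_j=0$ for all $j$. Since $\eta^2>0$, the Hodge index theorem implies $P=0$. Then (\ref{Nnef}) gives $M\cdot N\geq0$.

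\smallskip
\emph{Conclusion.} We have $K_Y^3=(q^*N)^3=0$. Let $\nu:Y'\to Y$ be a resolution as in \ref{terminal}. Its exceptional divisors are mapped to points, so (\ref{rr3}) becomes
$$\chi_{Y'}(t\,\nu^*K_Y)=\chi(\ko_Y)+\frac t{12}\,K_Y\cdot c_2.$$
By Lemma \ref{lem-chi} (i), the left hand side is unchanged if we replace $Y'$ by $W$. Comparing with (\ref{defM}), we find
$$K_Y\cdot c_2=12\,M\cdot N\geq0.$$
Now $\chi(\ko_Y)=\chi(\ko_X)=1$, so Reid's formula (\ref{reid}) gives $\sum(r_i-1/r_i)\geq24$. In particular $\Xi(Y)\geq25$, and Proposition \ref{prop-basket} yields $\rho(X)\geq13$.
\end{proof}

\subsection{Proof of the lower bounds}

\begin{proof}[Proof of Theorem \ref{main1}]
By Lemma \ref{lem-fib}, the curve $\psi(F)\subset Y$ is orthogonal to $\theta$ and has canonical degree $2g-2$. If $g=0$, this rules out case (B), and Proposition \ref{prop-A} applies.

Suppose that $g=1$. Since $\eta$ is nef and big, only finitely many curves of $S$ are orthogonal to it. Hence the only curve orthogonal to $\theta$ through a general point of $Y$ is the fiber of the invariant fibration. This curve is not rational, which rules out case (A). So Proposition \ref{prop-B} applies.
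\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $i$ be the least index such that $X_i$ has an automorphism of positive entropy. Then $i\geq1$, and the blow-up $X_i\to X_{i-1}$ falls under case (ii) of Proposition \ref{prop-exc}. Its center is a curve with normal bundle of degree zero, which has genus at most one by (\ref{hyp}). The invariant fibration then has genus at most one. By Theorem \ref{main1}, $\rho(X)\geq\rho(X_i)\geq12$.
\end{proof}

\begin{remark}\label{what-is-left}
Proposition \ref{prop-A} does not assume the existence of an invariant fibration. So if a smooth rationally connected threefold with $\rho(X)\leq11$ has an automorphism of positive entropy, every program as in Lemma \ref{lem-mmp} ends in case (B). Moreover, either there is no invariant fibration over a surface, or there is one of genus at least two. We leave these two situations open. In the second one, $K_Y$ has positive degree on the fibers and the class $N$ does not exist. This is the only reason for hypothesis (\ref{hyp}).
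\end{remark}

\section{Eleven lines in projective space}\label{sec-space}

An automorphism of a surface lifts to the projectivization of any invariant vector bundle; this source of examples is recorded in \cite[Sect. 2]{lesieutre}. To prove Theorem \ref{main3}, we look for an invariant bundle on a surface of Picard number eleven whose projectivization dominates $X_0$.

\subsection{Coble surfaces}\label{coble}
Let $S\to\PP^2$ be the blow-up of the ten nodes $p_1,\ldots,p_{10}$ of a general rational plane sextic. No three of them are collinear. Denote by $e_0$ the class of a line and by $e_1,\ldots,e_{10}$ the exceptional classes. For $n\leq10$, let $W_n$ be the group generated by the reflections of $\Pic(S)$ in the roots
$$e_0-e_1-e_2-e_3,\quad e_1-e_2,\quad\ldots,\quad e_{n-1}-e_n.$$
A theorem going back to Coble says that the image of $\Aut(S)$ in the isometry group of $\Pic(S)$ is a subgroup of finite index of $W_{10}$ \cite[Main Theorem]{cantat-dolgachev}.

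\begin{lemma}\label{lem-coble}
There is an automorphism $h$ of $S$ of positive entropy which fixes the class $\alpha=e_1-e_2$.
\end{lemma}
\begin{proof}
Put $\delta=3e_0-e_1-\cdots-e_9$, and consider
$$\beta_1=e_9-e_{10},\qquad\beta_2=e_3-e_4+3\delta.$$
The group $W_9$ is the affine Weyl group of type $E_8$, with null root $\delta$, and $\beta_2$ is one of its real roots. So the reflections in $\beta_1$ and $\beta_2$ belong to $W_{10}$. Their product $w$ fixes $\alpha$, since $\alpha\cdot\beta_1=\alpha\cdot\beta_2=0$.

We have $\beta_1^2=\beta_2^2=-2$ and $\beta_1\cdot\beta_2=3$. On the plane spanned by $\beta_1$ and $\beta_2$, the isometry $w$ has determinant $1$ and trace $7$. It therefore has the eigenvalue $(7+3\sqrt5)/2$. Some positive power of $w$ is induced by an automorphism $h$, which has the required properties.
\end{proof}

\subsection{Two skew lines and nine transversals}
Let $\ell_1$ and $\ell_2$ be disjoint lines in $\PP^3$, and $Z\to\PP^3$ their blow-up. A point outside $\ell_1\cup\ell_2$ lies on exactly one line meeting both. This identifies $Z$ with the $\PP^1$-bundle
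$$Z=\PP\bigl(\ko(-1,0)\oplus\ko(0,-1)\bigr)\longrightarrow\ell_1\times\ell_2=\PP^1\times\PP^1,$$
whose fibers are the strict transforms of the lines meeting $\ell_1$ and $\ell_2$.

\begin{proposition}\label{prop-space}
There are nine fibers of $Z\to\PP^1\times\PP^1$ such that the blow-up $X$ of $Z$ along them has an automorphism of positive entropy.
\end{proposition}
\begin{proof}
The pencils of lines through $p_1$ and $p_2$ define a morphism $S\to\PP^1\times\PP^1$. It contracts the strict transform of the line $\overline{p_1p_2}$ and the exceptional curves over $p_3,\ldots,p_{10}$, and so it is the blow-up of nine distinct points. The pull-backs of $\ko(1,0)$ and $\ko(0,1)$ have classes $e_0-e_1$ and $e_0-e_2$.

Let $X$ be the blow-up of $Z$ along the fibers over these nine points. Blowing up commutes with flat base change, so
$$X=Z\times_{\PP^1\times\PP^1}S=\PP\bigl(\ko_S(e_1-e_0)\oplus\ko_S(e_2-e_0)\bigr)\simeq\PP\bigl(\ko_S(\alpha)\oplus\ko_S\bigr).$$
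The automorphism $h$ of Lemma \ref{lem-coble} satisfies $h^*\ko_S(\alpha)\simeq\ko_S(\alpha)$, and hence lifts to $X$. Since $N^1(S)$ embeds equivariantly in $N^1(X)$, the lift has positive entropy.
\end{proof}

\section{Eleven lines in the quadric}\label{sec-quadric}

\subsection{One line and ten incident lines}
Consider the quadric $Q=\{x_0x_3+x_1x_4+x_2^2=0\}\subset\PP^4$ and the line $\ell=\{x_0=x_1=x_2=0\}$. Let $Z\to Q$ be the blow-up of $\ell$. The projection from $\ell$ identifies $Z$ with $\PP(\ke)\to\PP^2$, where $\ke$ is the kernel of
$$(x_0,\,x_1,\,x_2^2):\ \ko(1)\oplus\ko(1)\oplus\ko\longrightarrow\ko(2).$$
Away from the point $o=(0:0:1)$, the fibers are the strict transforms of lines of $Q$ meeting $\ell$. The bundle $\ke$ has trivial determinant, and its section $(x_1,-x_0,0)$ vanishes exactly on the reduced point $o$. We obtain an exact sequence
\begin{equation}\label{serre}
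0\longrightarrow\ko\longrightarrow\ke\longrightarrow\ki_o\longrightarrow0.
\end{equation}

\begin{proposition}\label{prop-quadric}
There are ten fibers of $Z\to\PP^2$, over points different from $o$, such that the blow-up $X$ of $Z$ along them has an automorphism of positive entropy.
\end{proposition}
\begin{proof}
Let $\varepsilon:S\to\PP^2$ be the surface of \ref{coble}, and $h$ an automorphism of $S$ of positive entropy. The periodic points of such an automorphism are Zariski dense \cite{xie}. Replacing $h$ by an iterate, we can assume that it fixes a point $s$ outside the exceptional curves of $\varepsilon$. We choose coordinates so that $\varepsilon(s)=o$.

The blow-up of $Z$ along the fibers over $p_1,\ldots,p_{10}$ is $X=\PP(\varepsilon^*\ke)$. By (\ref{serre}), the bundle $\varepsilon^*\ke$ is a non-split extension of $\ki_s$ by $\ko_S$. The same is true of $h^*\varepsilon^*\ke$. Since $H^1(S,\ko_S)=H^2(S,\ko_S)=0$, we have
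$$\Ext^1(\ki_s,\ko_S)\simeq\Ext^2(\ko_s,\ko_S)\simeq\CC.$$
The two bundles are therefore isomorphic, and $h$ lifts to an automorphism of $X$ of positive entropy.
\end{proof}

Propositions \ref{prop-space} and \ref{prop-quadric} prove Theorem \ref{main3}. Both threefolds have Picard number twelve, so the bound $\rho(X)\geq12$ is sharp in Theorems \ref{main1} and \ref{main2}.

\subsection{Non-rational examples}\label{non-rational}
Rational connectedness enters the proof of Proposition \ref{prop-A} through the fact that the base is a rational surface, so that $K_S$ is not numerically trivial. Without it the conclusion is false.

Let $S$ be a very general intersection of divisors of bidegrees $(1,1)$ and $(2,2)$ in $\PP^2\times\PP^2$. It is a K3 surface of Picard number two, and the composition of the two covering involutions has positive entropy \cite{wehler}. The product $S\times\PP^1$ is then a uniruled threefold of Picard number three, with an automorphism of positive entropy and an invariant fibration of genus zero.

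\end{document}
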